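\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\dist}{dist}
\newcommand{\bd}{\partial_\infty}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}

\title[The conformal dimension of a random group]{The conformal dimension of a random group:\\ exact asymptotics at every density}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $G$ be a random group in Gromov's density model, with $m$ generators, relators of length $l$, and density $0<d<1/2$. We prove that
\[
\frac{\Cdim(\bd G)}{l\log(2m-1)}\longrightarrow \max_{t>0}\frac{1-(1-2d)\coth t}{4t}
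\]
in probability as $l\to\infty$. The critical exponent of the first $\ell^p$-cohomology of $G$ has the same asymptotics. It follows that the density is recovered, in the limit, from the conformal dimension and the Euler characteristic. This answers a question of Gromov, Pansu and Ollivier at all densities below $1/2$.
\end{abstract}

\maketitle

\section{Introduction}

Fix $m\ge2$ and $0<d<1/2$, and put $q=2m-1$ and $n=\lfloor q^{dl}\rfloor$. A \emph{random group at density $d$} is
\[
G=\langle s_1,\dots,s_m\mid r_1,\dots,r_n\rangle ,
\]
where the $r_i$ are independent, uniformly chosen cyclically reduced words of length $l$. A property holds \emph{asymptotically almost surely} (a.a.s.) if its probability tends to $1$ as $l\to\infty$.

The group $G$ is a.a.s.\ hyperbolic, and its boundary $\bd G$ is a Menger curve whatever the value of $d$. Gromov \cite[9.B]{Gr}, and Pansu and Ollivier \cite[IV.b]{O05}, asked whether the density can be detected from the group, in particular by means of conformal dimension.

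We consider two quasi-isometry invariants. The \emph{conformal dimension} $\Cdim(\bd G)$ is the infimal Hausdorff dimension of an Ahlfors regular space quasisymmetric to $\bd G$. For the second, let $D^p(G)$ be the space of functions $f\colon G\to\R$ whose differences along the edges of the Cayley graph are $p$-summable, and put
\[
\ell^pH^1(G)=D^p(G)/(\ell^p(G)+\R),\qquad p(G)=\inf\{p\ge1:\ell^pH^1(G)\ne0\}.
\]

\subsection*{Previous results}
Mackay \cite{M12} proved an upper bound for $\Cdim(\bd G)$ which is linear in $l$, and a lower bound of order $l/\log l$ for $d<1/16$. In \cite{M16} he showed that for $d<1/8$ the conformal dimension is $dl\log q/|\log d|$ up to a bounded factor. He deduced that in this range the group determines $d$ up to a power, and observed that a complete answer would need bounds whose ratio tends to $1$. Linear lower bounds were then obtained by Oppenheim \cite{Op} for $d>1/3$ (with $l$ divisible by $3$), and by Frost \cite{Fr} for all $d<1/2$. These results are summarised in \cite[Corollary 1.3]{Fr} as
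\[
\frac{d}{C|\log d|}\le\frac{\Cdim(\bd G)}{l\log q}\le\frac{Cd}{(1-2d)|\log d|}\qquad\text{a.a.s.}
\]
They do not show that the middle term converges at any density, and they leave open whether it stays bounded as $d\to1/2$.

\subsection*{New results}
Define
\begin{equation}\label{eq:c}
c(d)=\max_{0<z<d}\ \frac{d-z}{\log\big(1+\frac{1-2d}{z}\big)}=\max_{t>0}\frac{1-(1-2d)\coth t}{4t}.
\end{equation}
The two expressions are related by the substitution $e^{2t}=1+(1-2d)/z$.

\begin{theorem}\label{thm:main}
Let $m\ge2$, $0<d<1/2$ and $\eps>0$. A random group $G$ at density $d$ a.a.s.\ satisfies
\[
(c(d)-\eps)\,l\log(2m-1)\le p(G)\le\Cdim(\bd G)\le(c(d)+\eps)\,l\log(2m-1).
\]
\end{theorem}

By \cite[Theorem 1.6]{EB}, the result is unchanged if Ahlfors regularity is dropped from the definition of conformal dimension.

The function $c$ is a finite supremum of affine functions, so it is convex and continuous. Moreover
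\begin{equation}\label{eq:ends}
c(d)\sim\frac{d}{|\log d|}\quad(d\to0),\qquad c(d)\sim\frac1{16(1-2d)}\quad(d\to\tfrac12).
\end{equation}
For the first relation, use $z<d$ for the upper bound and $z=d/|\log d|$ for the lower bound. For the second, the inequalities $x/(1+x)\le\log(1+x)\le x$ give $d^2\le4(1-2d)c(d)\le(1-d)^2$. Finally,
\[
\Psi(d):=\frac{c(d)}d=\max_{0<u<1}\frac{1-u}{\log\big(1+(d^{-1}-2)/u\big)}
\]
is strictly increasing. By \eqref{eq:ends} it is a homeomorphism from $(0,1/2)$ onto $(0,\infty)$.

\begin{corollary}\label{cor:density}
For every $m\ge2$ and $0<d<1/2$, the isomorphism invariant
\[
\Psi^{-1}\left(\frac{\Cdim(\bd G)}{\log\chi(G)}\right)
\]
converges in probability to $d$. Hence random groups at two different densities are a.a.s.\ not isomorphic, whatever their fixed numbers of generators and however their two relator lengths tend to infinity. If they have the same number of generators and the same relator length, they are a.a.s.\ not quasi-isometric.
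\end{corollary}

\begin{proof}
The presentation is a.a.s.\ aspherical, so $\chi(G)=1-m+n$ and $\log\chi(G)\sim dl\log q$. Apply Theorem \ref{thm:main}, and note that $c$ is strictly increasing.
\end{proof}

\subsection*{The method}
A complex $Y$ with $E(Y)$ edges and $F(Y)$ faces is expected to have about $q^{E(Y)-(1-d)lF(Y)}$ based copies in the Cayley complex. This exponent is analogous to the dimension functions of Shelah--Spencer \cite{SS} and Hrushovski \cite{Hr}. Section \ref{sec:count} proves the counting estimate that we need.

For the upper bound (Section \ref{sec:upper}) we replace the word length of $g$ by the least exponent of a planar complex joining $1$ to $g$. The main step is an isoperimetric inequality with weights that decay exponentially in this new length, Proposition \ref{prop:weighted}. Its proof reduces to an estimate on a single face, and that estimate produces \eqref{eq:c}. No small cancellation condition is used.

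The extremal face is a brick with bottom $zl$, vertical sides $(d-z)l$ and top $(1-2d+z)l$. For the lower bound (Section \ref{sec:lower}) we stack a bounded number of layers of nearly extremal bricks. Averaging over all copies of the stack gives an operator that contracts $\ell^p$-gradients. The stack is a finite piece of one sheet of a round tree in the sense of \cite{Gr,M12,M16}, and Lemma \ref{lem:equi} plays the role of the perfect matchings in \cite[Section 7]{M16}.

\section{Preliminaries and a counting estimate}\label{sec:count}

Let $X$ be the Cayley complex of $G$. It has one face for each pair $(g,i)$, attached along the path that starts at $g$ and reads $r_i$. Distances and geodesics are taken in the $1$-skeleton. We write $|g|$ for word length and $B(r)$ for the ball of radius $r$ about $1$, so that $|B(r)|\le2q^r$. A \emph{diagram} is a van Kampen diagram $\phi\colon D\to X$, not necessarily homeomorphic to a disc. Every closed path in $X$ bounds a reduced diagram. Throughout, $l$ is large in terms of all fixed parameters.

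We use the following known results.

\begin{theorem}[Gromov \cite{Gr}, Ollivier \cite{O05,O07}, Dahmani--Guirardel--Przytycki \cite{DGP}]\label{thm:known}
Fix $d<d_1<1/2$. The following hold a.a.s.
\begin{enumerate}
\item $G$ is non-elementary hyperbolic, its presentation is aspherical, and $\bd G$ is a Menger curve.
\item Every reduced diagram satisfies $|\partial D|\ge(1-2d_1)\,lF(D)$.
\item Geodesic triangles in $X$ are $\Delta$-thin with $\Delta\le C_d\,l$, where $C_d$ depends only on $d$.
\end{enumerate}
\end{theorem}

Here $\Delta$-thin means that points with the same image in the comparison tripod are at distance at most $\Delta$. By (2), a nonempty reduced word that is trivial in $G$ has length at least $(1-2d_1)l$. The same bound holds for every embedded cycle in a reduced diagram.

\begin{theorem}[Bourdon--Kleiner {\cite[Theorem 3.8]{BK}}]\label{thm:BK}
Let $\Gamma$ be a non-elementary hyperbolic group with connected boundary. Then $\Cdim(\bd\Gamma)$ is the infimum of the $p\ge1$ with the following property: for any distinct $\xi,\xi'\in\bd\Gamma$, some $f\in D^p(\Gamma)$ extends continuously to $\Gamma\cup\bd\Gamma$ with $f(\xi)\ne f(\xi')$.
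\end{theorem}

Such an $f$ does not lie in $\ell^p(\Gamma)+\R$. This gives the middle inequality of Theorem \ref{thm:main}.

\medskip
A \emph{complex} will mean a finite $2$-complex whose faces are $l$-gons attached along non-backtracking closed edge paths. Each face has $l$ \emph{sides}, and each side lies on an edge. Put
\[
\delta_t(Y)=E(Y)-(1-t)\,lF(Y).
\]
A combinatorial map $\phi\colon Y\to X$ assigns to each side a pair $(i,j)$, meaning that the side reads the $j$th letter of $r_i$. We call $\phi$ \emph{reduced} if distinct sides on the same edge always receive distinct pairs. The inclusion of a finite subcomplex of $X$ is reduced. So is the restriction of a reduced diagram to a subcomplex.

Call $Y$ \emph{$K$-small} if it is connected, has at most $K$ faces and at most $Kl$ edges, has at most two vertices of valence one, and has no embedded cycle shorter than $l/K$.

\begin{proposition}\label{prop:count}
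Fix $K\ge1$ and $\eps>0$. A.a.s.\ the following hold for every $s\in\R$.
\begin{enumerate}
\item[(a)] At most $q^{s+\eps l}$ elements of $G$ have the form $\phi(o)^{-1}\phi(x)$, where $o,x$ are vertices of a $K$-small complex $Y$ with $\delta_d(Y)\le s$, and $\phi\colon Y\to X$ is reduced.
\item[(b)] At most $q^{s+\eps l}$ subcomplexes $Y\subset X$ are $K$-small, contain $1$, are unions of closed faces, and have $\delta_d(Y)\le s$.
\end{enumerate}
\end{proposition}

The treatment of repeated relators in the proof is Ollivier's \cite[Chapter V]{O05}. It is applied to non-planar complexes in \cite{Od,GM,Ts}.

\begin{proof}
\emph{Step 1: there are polynomially many shapes.}
Let $Y$ be $K$-small and let $r=\lfloor l/(5K)\rfloor$. Choose a maximal set of vertices with pairwise distances greater than $r$. Since $Y$ is connected and $E(Y)\le Kl$, its size is bounded in terms of $K$. A shortest-path spanning forest rooted at these vertices has depth at most $r$. An edge outside the forest with both ends in one tree, or two such edges joining the same pair of trees, would give an embedded cycle of length at most $4r+2<l/K$. So the $1$-skeleton has bounded first Betti number.

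As there are at most two vertices of valence one, the vertices of valence other than two, together with two marked vertices $o,x$, cut the $1$-skeleton into a bounded number of arcs. An attaching path needs at least $l/K$ steps to return to a vertex, so it traverses each arc a bounded number of times. Hence the number of triples $(Y,o,x)$, up to isomorphism, is bounded by a polynomial in $l$.

A \emph{shape} is such a triple together with a first side and an orientation for each face, and a partition of the faces into classes $1,\dots,k$ of sizes $m_1\ge\dots\ge m_k\ge1$. Each side then has a pair (class, position), and we require distinct sides on the same edge to have distinct pairs. There are polynomially many shapes. Each reduced map has a shape, in which two faces lie in the same class exactly when they carry the same relator index.

\emph{Step 2: a first moment bound.}
Fix a shape and order the pairs lexicographically. Call a side \emph{forced} if its pair is not the smallest on its edge. If $E_0$ edges carry no side, there are $lF(Y)-E(Y)+E_0$ forced sides. Let $t_i$ be the number of positions at which some face of class $i$ has a forced side. Then
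\begin{equation}\label{eq:forced}
lF(Y)-E(Y)+E_0\le\sum_i m_it_i .
\end{equation}
Let $Z_i$ be the number of ways to assign distinct relator indices to the classes $1,\dots,i$ so that the resulting labels agree on every edge. Put $\sigma_i=\sum_{j\le i}(dl-t_j)$.

Reveal the letters of $i$ independent uniform reduced words in lexicographic order. At a forced position the required letter is determined by earlier letters, and it appears with conditional probability at most $1/q$. A uniform reduced word is cyclically reduced with probability at least $1/2$. Therefore $\EE Z_i\le2^iq^{\sigma_i}$. Let $\eps'=\eps/(K+2)$. By Markov's inequality, a.a.s.
\[
Z_i\le q^{\sigma_i+\eps'l}\quad\text{for all shapes and all }i.
\]

\emph{Step 3: counting.}
If $Z_k\ge1$, then every $Z_i\ge1$, so every $\sigma_i\ge-\eps'l$. Put $m_{k+1}=0$. By \eqref{eq:forced} and summation by parts,
\[
\delta_d(Y)-E_0\ge\sum_im_i(dl-t_i)=\sum_i(m_i-m_{i+1})\sigma_i\ge\sigma_k-K\eps'l .
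\]
So the faces can be given relator indices in at most $q^{\delta_d(Y)-E_0+(K+1)\eps'l}$ ways. This bound also holds if there are no faces.

The edges carrying no side form a bounded number of arcs. An arc of length $j$ represents one of at most $2q^j$ elements of $G$. These elements and the relator indices determine $\phi(o)^{-1}\phi(x)$. Summing over shapes proves (a). In (b) we have $E_0=0$, so the shape, the indices and the condition $\phi(o)=1$ determine the subcomplex.
\end{proof}

\section{The upper bound}\label{sec:upper}

Fix $d<d_1<d_2<1/2$ and assume the conclusions of Theorem \ref{thm:known}. In this section
\[
\beta_i=1-2d_i,\qquad\theta=d_2-d_1,\qquad\delta=\delta_{d_2}.
\]
A \emph{$1$-form} is an antisymmetric real function on oriented edges. We evaluate it on paths and $1$-chains by summation. For a function $f$ on vertices and an edge $e$ from $u$ to $v$, write $\mathrm df(e)=f(v)-f(u)$. Faces of diagrams are oriented anticlockwise.

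\begin{lemma}\label{lem:flow}
Let $D$ be a reduced diagram. There is a $1$-form $\eta$ on $D$ with $|\eta|\le1$ and $\eta(\partial R)=\beta_2l$ for every face $R$. Every subcomplex $Y\subset D$ satisfies $lF(Y)\le2E(Y)$ and $\delta(Y)\ge\theta E(Y)$.
\end{lemma}

\begin{proof}
For a set $U$ of faces, let $\partial U$ be the set of edges carrying exactly one side of a face of $U$. We claim that $|\partial U|\ge\beta_1l|U|$. We may assume that the union of the closed faces in $U$ is connected. Filling in its bounded complementary regions gives a reduced diagram with at least $|U|$ faces. Its boundary path uses only edges of $\partial U$, each at most once. The claim follows from Theorem \ref{thm:known}(2).

In the dual graph, give each edge capacity one, put a source of strength $\beta_2l$ at each face, and put a sink at the outer region. By the claim and the max-flow min-cut theorem, a flow with these sources exists. The flux across each edge defines $\eta$.

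Applying the claim to the faces of $Y$ gives $2E(Y)\ge(1+\beta_1)lF(Y)$, that is, $E(Y)\ge(1-d_1)lF(Y)$. Both remaining assertions follow.
\end{proof}

\subsection{A length function and its growth}
Say that $Y$ \emph{represents} $g\in G$ if $Y$ is a connected subcomplex of a reduced diagram $\phi\colon D\to X$ and has vertices $o,x$ with $\phi(o)^{-1}\phi(x)=g$. Define
\[
\rho(g)=\inf\{\delta(Y):Y\text{ represents }g\}.
\]
By Lemma \ref{lem:flow}, and since a path is a diagram,
\begin{equation}\label{eq:rho}
\theta|g|\le\rho(g)\le|g|.
\end{equation}

\begin{proposition}\label{prop:growth}
For each $\eps>0$, a.a.s.\ $\sum_{g\in G}q^{-(1+\eps)\rho(g)}<\infty$.
\end{proposition}

\begin{proof}
Fix an integer $K\ge6/(\theta\eps)$. Let $\Sigma$ be the set of elements represented by some $Y$ with $E(Y)\le K^2l$. For $g\in\Sigma$, let $\rho_K(g)\in[0,K^2l]$ be the least value of $\delta(Y)$ among these representatives.

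Repeatedly deleting vertices of valence one other than $o$ and $x$, with their edges, decreases $\delta$. It leaves a $K'$-small complex, where $K'=\max(2K^2,1/\beta_1)$. Since $\delta_d\le\delta$, Proposition \ref{prop:count}(a) shows that a.a.s., for every $s$, at most $q^{s+l/2}$ elements of $\Sigma$ have $\rho_K\le s$. Hence
\[
\sum_{g\in\Sigma}q^{-\rho_K(g)-l}\le(K^2l+1)\,q^{1-l/2}<1 .
\]
Give $g\in\Sigma$ the \emph{cost} $\rho_K(g)+l$. For $g\in G$, let $\rho^*(g)$ be the least total cost of a factorisation of $g$ into elements of $\Sigma$. Summing a geometric series gives $\sum_gq^{-\rho^*(g)}<\infty$. It now suffices to prove that
\begin{equation}\label{eq:slab}
\rho^*(g)\le(1+\eps)\delta(Y)+4l\quad\text{whenever $Y$ represents $g$.}
\end{equation}

Write $E=E(Y)$, and call $\dist_Y(o,v)$ the level of a vertex $v$. Given a residue $j$ modulo $Kl$, delete the edges joining levels $i$ and $i+1$ for all $i\equiv j$, and delete the faces containing them. Each face is deleted for at most $l$ residues. So we can choose $j$ for which at most $F(Y)/K$ faces are deleted. The remaining complex $Y'$ has
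\[
\delta(Y')\le\delta(Y)+lF(Y)/K\le\delta(Y)+2E/K .
\]
A shortest path from $o$ to $x$ in $Y$ contains $k\le E/(Kl)+1$ deleted edges, each of cost at most $2l$. They separate $k+1$ segments of length less than $Kl$, which lie in distinct components $Y_0,\dots,Y_k$ of $Y'$.

Consider the element read along the $i$th segment. If $E(Y_i)\le K^2l$, it has cost at most $l+\delta(Y_i)$. Otherwise we represent it by the segment itself, at cost at most $l+Kl\le l+E(Y_i)/K$. Every component of $Y'$ has $\delta\ge0$, so
\[
\rho^*(g)\le\delta(Y')+E/K+(3k+1)l\le\delta(Y)+6E/K+4l .
\]
Since $E\le\delta(Y)/\theta$, this proves \eqref{eq:slab}.
\end{proof}

\subsection{A weighted isoperimetric inequality}
Fix $0<\kappa<1/c(d_2)$ and put
\[
W(g)=e^{-\kappa\rho(g)/l},\qquad a_0=\min_{0\le z\le d_2}\Big((\beta_2+z)e^{-\kappa(d_2-z)}-z\Big).
\]
Then $a_0>0$. Indeed, the expression is positive at both endpoints, and for $0<z<d_2$ we have $\kappa(d_2-z)<\log(1+\beta_2/z)$ by \eqref{eq:c}.

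\begin{proposition}\label{prop:weighted}
Let $\phi\colon D\to X$ be a reduced diagram whose boundary path visits the vertices $v_1,\dots,v_L$ in cyclic order. For every vertex $o$ of a face of $D$,
\[
\sum_{i=1}^LW\big(\phi(o)^{-1}\phi(v_i)\big)\ge a_0l .
\]
\end{proposition}

\begin{proof}
Let $\eta$ be as in Lemma \ref{lem:flow}.

\emph{Step 1: every closed path $\gamma$ in $D$ through $o$ and a vertex $v$ satisfies}
\begin{equation}\label{eq:loop}
|\gamma|-\eta(\gamma)\ge2\rho\big(\phi(o)^{-1}\phi(v)\big).
\end{equation}
Let $w(R)$ be the winding number of $\gamma$ about the face $R$. Regard $w$ as a $2$-chain, equal to zero on the outer region. Then $\partial w$ is the $1$-chain of $\gamma$, so $\eta(\gamma)=\beta_2l\sum_Rw(R)$. Let $Y$ be the union of $\gamma$ and the closed faces with $w\ne0$. The winding number is constant on each component of the complement of $\gamma$, so $Y$ is connected. Thus $Y$ represents $\phi(o)^{-1}\phi(v)$.

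Put $w'=\max(w-1,0)$. Suppose that an edge $e$ of $Y$ carries $\deg e$ sides of faces of $Y$, and that $\gamma$ traverses it $M(e)$ times in total. We claim that
\[
M(e)\ge2-\deg e+|\partial w'(e)|.
\]
If $\deg e=0$, then $e$ lies on $\gamma$ and $\partial w(e)=0$, so $M(e)\ge2$. If $\deg e=1$ and $R$ is the adjacent face of $Y$, then $M(e)\ge|w(R)|\ge1+w'(R)$. If $\deg e=2$, then $M(e)\ge|\partial w(e)|\ge|\partial w'(e)|$. This proves the claim.

Sum the claim over the edges of $Y$, and use $\sum_e|\partial w'(e)|\ge\eta(\partial w')=\beta_2l\sum_Rw'(R)$. We get
\[
|\gamma|-\eta(\gamma)\ge2E(Y)-lF(Y)+\beta_2l\sum_R\big(w'(R)-w(R)\big)\ge2E(Y)-(1+\beta_2)lF(Y).
\]
The right side equals $2\delta(Y)$, which proves \eqref{eq:loop}.

\emph{Step 2: a height function.}
Give each oriented edge $e$ the length $1-\eta(e)\ge0$. Let $f_+(v)$ be the least length of a directed path from $o$ to $v$, and $f_-(v)$ the least length of a directed path from $v$ to $o$. The triangle inequality gives $\mathrm df_+\le1-\eta$ and $-\mathrm df_-\le1-\eta$. Applying these to both orientations of each edge, we get
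\[
|\eta+\mathrm df_+|\le1,\qquad|\eta-\mathrm df_-|\le1.
\]
Define
\[
h=\tfrac12(f_++f_-),\qquad\omega=\eta+\tfrac12(\mathrm df_+-\mathrm df_-).
\]
Then $\omega+\mathrm dh=\eta+\mathrm df_+$ and $\omega-\mathrm dh=\eta-\mathrm df_-$. Therefore
\begin{equation}\label{eq:calib}
|\omega|+|\mathrm dh|\le1\ \text{ on each edge},\qquad\omega(\partial R)=\beta_2l\ \text{ for each face }R.
\end{equation}
Also $h(o)=0$, and $h(v)\ge\rho(\phi(o)^{-1}\phi(v))\ge0$ by Step 1.

\emph{Step 3: a single face.}
Let $h(e)$ be the mean of $h$ at the ends of $e$, and define the $1$-form $\zeta(e)=\exp(-\kappa h(e)/l)\,\omega(e)$. Fix a face $R$, and let $h_R$ be the minimum of $h$ on its vertices.

Let the negative values of $\omega$ along $\partial R$ sum to $-zl$, where $z\ge0$. By \eqref{eq:calib} the positive values sum to $(\beta_2+z)l$, and the total variation of $h$ around $\partial R$ is at most
\[
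l-(\beta_2+2z)l=2(d_2-z)l.
\]
Hence $z\le d_2$. Since $\partial R$ is a closed path, $h_R\le h\le h_R+(d_2-z)l$ on it. It follows that
\[
\zeta(\partial R)\ge l\,e^{-\kappa h_R/l}\Big((\beta_2+z)e^{-\kappa(d_2-z)}-z\Big)\ge a_0l\,e^{-\kappa h_R/l}.
\]

Now sum over the faces. Every term is positive, and a face containing $o$ has $h_R=0$. So $\zeta(\partial D)\ge a_0l$. On the other hand, $|\omega|\le1$ and convexity of the exponential give
\[
\zeta(\partial D)\le\sum_ie^{-\kappa h(v_i)/l}\le\sum_iW\big(\phi(o)^{-1}\phi(v_i)\big).\qedhere
\]
\end{proof}

\subsection{Separating boundary points}
We use $W$ to build a metric in the manner of Floyd \cite{Fl}.

\begin{proposition}\label{prop:sep}
If $p\ge1$ and $W\in\ell^p(G)$, then $\Cdim(\bd G)\le p$.
\end{proposition}

\begin{proof}
The group is fixed in this proof, and constants may depend on it. We verify the condition of Theorem \ref{thm:BK}. Let $\lambda\colon\mathbb Z\to G$ be a geodesic from $\xi$ to $\xi'$. After a translation we may assume $\lambda(0)=1$.

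By \eqref{eq:rho}, $W$ decays exponentially in word length. A geodesic has at most $2j+1$ vertices in any ball of radius $j$. So we can choose $S>l$ such that
\begin{equation}\label{eq:far}
\dist(g,\lambda)>S-l\quad\Longrightarrow\quad\sum_{k\in\mathbb Z}W(g^{-1}\lambda(k))\le a_0l/2 .
\end{equation}
Define $V(x)=\sum_{g\in B(3S+1)}W(g^{-1}x)$. Then $V\in\ell^p(G)$, and $V$ decays exponentially. We claim that every path $\gamma$ from $\lambda(-j)$ to $\lambda(j')$, where $j,j'\ge1$, satisfies
\begin{equation}\label{eq:long}
\sum_{x\in\gamma}V(x)\ge\min(1,a_0l/2),
\end{equation}
with vertices counted with multiplicity. This is clear if $\gamma$ meets $B(3S+1)$, since $W(1)=1$. Suppose that it does not.

For each $x\in G$ choose a nearest point $\lambda(k(x))$ of $\lambda$. Put $\psi(x)=1$ if $k(x)>0$, and $\psi(x)=0$ otherwise. Let $\vartheta$ be the $1$-form equal to $\mathrm d\psi$ on edges with both ends within distance $S$ of $\lambda$, and zero on other edges. If $\vartheta$ is nonzero on an edge, the values of $k$ at its ends differ by at most $2S+1$, and exactly one of them is positive. So $\vartheta$ is supported in $B(3S+1)$. It therefore takes the value $1$ on the loop formed by $\lambda|_{[-j,j']}$ and the reverse of $\gamma$.

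Fill this loop with a reduced diagram $\phi\colon D\to X$. Some face $R$ has $\vartheta(\phi(\partial R))\ne0$. It has a vertex $o$ with $\phi(o)\in B(3S+1)$. It also has a vertex whose image is at distance greater than $S$ from $\lambda$, since otherwise $\vartheta=\mathrm d\psi$ along its boundary. Hence $\dist(\phi(o),\lambda)>S-l$. Proposition \ref{prop:weighted} and \eqref{eq:far} give $\sum_{x\in\gamma}W(\phi(o)^{-1}x)\ge a_0l/2$. This proves \eqref{eq:long}.

Give each edge $xx'$ of the Cayley graph the length $V(x)+V(x')$, and let $\dist_V$ be the resulting path metric. By exponential decay, the $V$-length of a geodesic tends to zero, uniformly, as its distance from $1$ tends to infinity. So every sequence in $G$ converging to a boundary point is $\dist_V$-Cauchy. Therefore
\[
f(x)=\lim_{j\to\infty}\dist_V(\lambda(-j),x)
\]
is well defined and extends continuously to $G\cup\bd G$. It changes by at most $V(x)+V(x')$ along an edge $xx'$, so $f\in D^p(G)$. Finally $f(\xi)=0$, while $f(\xi')>0$ by \eqref{eq:long}.
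\end{proof}

By Proposition \ref{prop:growth}, a.a.s.\ $W\in\ell^p(G)$ for $p=(1+\eps)\kappa^{-1}l\log q$. We may take $\eps$ arbitrarily small, $d_2$ arbitrarily close to $d$, and $\kappa^{-1}$ arbitrarily close to $c(d_2)$. Since $c$ is continuous, Proposition \ref{prop:sep} proves the upper bound in Theorem \ref{thm:main}.

\section{The lower bound}\label{sec:lower}

Fix $0<c_0<c(d)$ and put $p=c_0l\log q$. We show that a.a.s.\ $\ell^{p'}H^1(G)=0$ for all $1\le p'\le p$. By \eqref{eq:c} we can choose $y,z>0$ with
\begin{equation}\label{eq:params}
y+z<d,\qquad H:=\frac{1-z-2y}{z}>1,\qquad\log H<y/c_0 .
\end{equation}
Put $\beta=1-2d$ and $\tau=\min(z,\beta/8)$. We use Theorem \ref{thm:known} with $1-2d_1=\beta/2$.

Let $N$ be a positive integer, to be chosen at the end independently of $l$. The word ``bounded'', the constants $C$ and the terms $o(1)$ may depend on $N$ and on the other fixed parameters. They are uniform in all other choices. The constants $C_0$, $C_1$ and $C_d$ do not depend on $N$.

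\subsection{Stacks of bricks}
Let $a=\lceil zl\rceil$ and $b=\lceil yl\rceil$. For each integer $1\le k\le\tau l$ we fix a planar complex $A=A_k$ with $N$ layers, built as follows.

Start with a horizontal path $P_0$ of length $k$, and call its left end $o$. Given a horizontal path $P_{j-1}$, divide it into $\lceil|P_{j-1}|/a\rceil$ segments of length at most $a$. At each division point, including both ends, erect a vertical path of length $b$, called a \emph{rung} of layer $j$. Above each segment, join the tops of the two adjacent rungs by a horizontal path whose length makes the resulting cycle have length $l$. Fill this cycle with a face. The new horizontal paths together form $P_j$.

We have
\[
|P_j|=\lceil|P_{j-1}|/a\rceil(l-2b)-|P_{j-1}|\le H|P_{j-1}|+l.
\]
So $F(A)$ is bounded, and
\begin{equation}\label{eq:top}
|P_N|\le C_1H^Nl,\qquad C_1=H/(H-1).
\end{equation}

The endpoints of the rungs cut the $1$-skeleton of $A$ into a bounded number of \emph{arcs}. Call a labelling of arcs \emph{admissible} if
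\begin{itemize}
\item each rung, read upwards, carries a reduced word that begins and ends with $s_1$;
\item each horizontal arc, read rightwards, carries a reduced word that begins and ends with $s_2$.
\end{itemize}
The number $\Omega_j$ of admissible labels for an arc of length $j$ satisfies $\Omega_j\ge q^{j-3}$. In an admissible labelling, the edges leaving any vertex have distinct labels. So non-backtracking paths read reduced words, and faces read cyclically reduced words. A \emph{base word} is an admissible label of $P_0$, for some $1\le k\le\tau l$.

A \emph{realisation} of $A$ is an admissible labelling together with an injective assignment of relator indices to the faces, such that each face reads its relator anticlockwise from its lower left corner. It determines a map $\phi\colon A\to X$ with $\phi(o)=1$. For a base word $w$, let $\PP_w$ be the uniform measure on the realisations of $A_{|w|}$ in which $P_0$ reads $w$. Here $|w|$ denotes the length of the word.

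\begin{lemma}\label{lem:equi}
A.a.s.\ the following hold for every base word $w$, with $A=A_{|w|}$.
\begin{enumerate}
\item There are at least $C^{-1}q^{\delta_d(A)-|w|}$ realisations in which $P_0$ reads $w$.
\item Choose one rung in each layer, and an admissible label for each chosen rung. The $\PP_w$-probability that these rungs have these labels is $(1+o(1))\Omega_b^{-N}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $Q\le2q^l$ be the number of cyclically reduced words of length $l$. Take a face of some $A_k$, and prescribe admissible labels on its bottom and on one of its two rungs. The number of indices $i$ for which $r_i$ extends this to an admissible labelling of the boundary of the face is binomial, with mean
\[
\frac nQ\prod_\alpha\Omega_{|\alpha|}\ge C^{-1}q^{dl-a-b}.
\]
The product is over the remaining arcs of the face. This mean does not depend on the prescribed labels, and it grows exponentially in $l$ because $y+z<d$. There are only exponentially many prescriptions. By Chernoff's inequality, a.a.s.\ all of these numbers are within a factor $1\pm1/l$ of their means.

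Now fix $w$ and the labels in (2). Fill the layers from the bottom up. Within each layer, work outwards from the chosen rung. When a face is reached, exactly its bottom and one of its rungs have been labelled. Excluding the boundedly many indices already used has a negligible effect. So the number of realisations is
\[
(1+o(1))\,(n/Q)^{F(A)}\prod_\alpha\Omega_{|\alpha|},
\]
where $\alpha$ now runs over all arcs other than $P_0$ and the chosen rungs. The main term is independent of the prescribed labels, which proves (2). Summing over those labels proves (1).
\end{proof}

\subsection{Almost all realisations are convex}
Call a realisation \emph{convex} if $\phi$ is injective on the $1$-skeleton, and every geodesic of $X$ joining two vertices of $\phi(A)$ lies in $\phi(A)$.

\begin{lemma}\label{lem:convex}
A.a.s., for every base word $w$, we have $\PP_w(\text{not convex})=o(1)$. Moreover, for every vertex $v\in P_N$ and every $g\in G$,
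\begin{equation}\label{eq:spread}
\PP_w\big(\text{convex, and }\phi(v)=g\big)\le Cq^{-Nyl}.
\end{equation}
\end{lemma}

\begin{proof}
Consider a realisation, and write $\bar A=\phi(A)$. Distinct faces have distinct indices, so $F(\bar A)=F(A)$ and $\delta_d(\bar A)\le\delta_d(A)$.

\emph{Claim. If the realisation is not convex, then $\bar A$ lies in a connected union $Y\subset X$ of boundedly many closed faces with $\delta_d(Y)\le\delta_d(A)-\beta l/4$.}

We use chains with coefficients in $\mathbb Z/2$, and identify them with their supports. If $\phi$ identifies two distinct vertices $v,v'$, let $\gamma$ be the trivial path at their image. Otherwise $\phi$ is injective on the $1$-skeleton, and we choose vertices $v,v'$ and a geodesic $\gamma$ from $\phi(v)$ to $\phi(v')$ that is not contained in $\bar A$.

Join $v$ to $v'$ by an embedded path in $A$. Its image and $\gamma$ form a loop of length at most $2E(A)$. By Theorem \ref{thm:known}(2), this loop bounds a $2$-chain with boundedly many faces. Remove from the chain the faces that belong to $\bar A$, and add the boundaries of the corresponding faces of $A$ to the path. We obtain
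\begin{equation}\label{eq:chain}
\gamma+\phi_*\alpha=\partial U,
\end{equation}
where $\alpha$ is a $1$-chain in $A$ with $\partial\alpha=v+v'$, and $U$ is a bounded set of faces of $X$, none in $\bar A$. Let $Y$ be the union of $\bar A$ and the closed faces in $U$. By \eqref{eq:chain}, $Y$ contains $\gamma$. The faces in components of $Y$ disjoint from $\bar A$ form a cycle, so we discard them. Then $Y$ is connected.

Suppose first that $U\ne\emptyset$. Let $E'$ be the number of edges of $Y$ outside $\bar A$, and let $E''$ of these lie on $\gamma$. By \eqref{eq:chain}, each of the latter carries at least one side of a face of $U$, and each of the other $E'-E''$ carries at least two. Each edge of $\phi_*\alpha\setminus\gamma$ lies in $\bar A$ and carries at least one such side. The chain $\phi_*\alpha$ has the same boundary as the geodesic $\gamma$, so $|\phi_*\alpha|\ge|\gamma|$. Consequently
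\[
|\phi_*\alpha\setminus\gamma|\ge|\gamma\setminus\phi_*\alpha|\ge E''.
\]
Counting sides gives $l|U|\ge E''+2(E'-E'')+E''=2E'$. Thus
\[
\delta_d(Y)=\delta_d(\bar A)+E'-(1-d)l|U|\le\delta_d(A)-\beta l/2 .
\]

Suppose now that $U=\emptyset$. Then $\gamma=\phi_*\alpha$ lies in $\bar A$. So we are in the case $\phi(v)=\phi(v')$, and $\phi_*\alpha=0$. The chain $\alpha$ contains an embedded path from $v$ to $v'$. This path reads a nonempty reduced word that is trivial in $G$, so $|\alpha|\ge\beta l/2$. Since $\phi_*\alpha=0$, the edges of $\alpha$ can be grouped into pairs with equal images. Hence $E(\bar A)\le E(A)-\beta l/4$, and $Y=\bar A$ satisfies the claim.

The complexes $Y$ in the claim are $K$-small for some $K$ independent of $l$. Each contains the images of at most $K^{F(A)}$ realisations, because a realisation is determined by its relator indices. Apply Proposition \ref{prop:count}(b) with $\eps=\beta/16$. It shows that $A$ has at most $Cq^{\delta_d(A)-3\beta l/16}$ non-convex realisations. As $|w|\le\beta l/8$, Lemma \ref{lem:equi}(1) gives
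\[
\PP_w(\text{not convex})\le Cq^{-\beta l/16}.
\]

For \eqref{eq:spread}, fix a geodesic word for $g$. If the realisation is convex and $\phi(v)=g$, then some embedded path from $o$ to $v$ in $A$ reads this word. There are boundedly many embedded paths from $o$ to $v$, and each traverses a whole rung in every layer. For a given path, the word therefore prescribes the label of one rung in each layer. By Lemma \ref{lem:equi}(2), this has probability at most $2\Omega_b^{-N}\le Cq^{-Nyl}$.
\end{proof}

\subsection{A convolution estimate}
Let $\pi(g)f(x)=f(xg)$, so that $\pi(g)\pi(g')=\pi(gg')$. For a finitely supported function $\mu$, put $\pi(\mu)=\sum_g\mu(g)\pi(g)$. The next lemma is a form of the rapid decay inequality of Haagerup, Jolissaint and de la Harpe \cite{Ha,Jo,dlH}. We include a proof because we need the dependence on $\Delta$.

\begin{lemma}\label{lem:RD}
Let $\mu\ge0$ be supported in $B(r)$, and put $\Lambda=(r+1)^2|B(\Delta+2)|^{3/2}$. For $p\ge2$,
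\[
\|\pi(\mu)\|_{\ell^p\to\ell^p}\le\big(\Lambda^2\|\mu\|_\infty\big)^{1/p}\,\|\mu\|_1^{1-1/p}.
\]
\end{lemma}

\begin{proof}
For each $g\in G$ fix a geodesic $g[0],\dots,g[|g|]$ from $1$ to $g$. The matrix of $\pi(\mu)$ has entries $\mu(x^{-1}x')$. To a pair $(x,x')$ with $g=x^{-1}x'\in B(r)$, associate
\[
k=\big\lfloor\tfrac12(|x|+|x'|-|g|)\big\rfloor,\quad i=|x|-k,\quad j=|x'|-k,\quad t=x[k]^{-1}x'[k].
\]
Then $0\le i,j\le|g|\le r$. Thinness of the triangle with vertices $1,x,x'$ gives $t\in B(\Delta)$ and $\dist(x[k],x\cdot g[i])\le\Delta+2$.

Split the matrix into at most $(r+1)^2|B(\Delta)|$ matrices according to $(i,j,t)$. Within one of these, the vertex
\[
u=x[|x|-i]=x'[|x'|-j]\,t^{-1}
\]
is determined by the row $x$ alone, and also by the column $x'$ alone. So this matrix is an orthogonal direct sum of blocks indexed by $u$. Since $x^{-1}u\in g[i]B(\Delta+2)$, each $g$ occurs at most $|B(\Delta+2)|$ times in a block. The Hilbert--Schmidt norm of a block is therefore at most $|B(\Delta+2)|^{1/2}\|\mu\|_2$. Hence
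\[
\|\pi(\mu)\|_{\ell^2\to\ell^2}\le\Lambda\|\mu\|_2\le\Lambda(\|\mu\|_\infty\|\mu\|_1)^{1/2}.
\]
The norm of $\pi(\mu)$ on $\ell^\infty$ is at most $\|\mu\|_1$. Riesz--Thorin interpolation completes the proof.
\end{proof}

\subsection{Contracting gradients}
For $f\in D^p(G)$ put
\[
\nabla_gf=\pi(g)f-f,\qquad[f]=\max_{g\in B(l)}\|\nabla_gf\|_p .
\]
We have $\nabla_{gg'}f=\nabla_gf+\pi(g)\nabla_{g'}f$. So $\|\nabla_gf\|_p$ is a symmetric subadditive function of $g$, and it is at most $\lceil|g|/l\rceil[f]$.

There is a constant $C_0$, depending only on $\tau$, such that
\begin{equation}\label{eq:base}
[f]\le C_0\max\{\|\nabla_wf\|_p:w\text{ a base word}\}.
\end{equation}
To see this, cut a reduced word of length at most $l$ into at most $\lceil2/\tau\rceil$ pieces $u$ of length at most $\tau l-4$. For suitable signs, $s_2s_1^{\pm1}us_1^{\pm1}s_2$ is a base word. The words $s_2$ and $s_2s_1^{\pm1}s_2$ are base words too. So each $u$ is a product of nine base words or inverses of base words.

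Let $\nu$ be the law in $G$ of the product of $N$ independent, uniformly chosen admissible rung labels. Put $T=\pi(\nu)$. Since $\nu$ is supported in $B(Nl)$,
\begin{equation}\label{eq:step}
\|Tf-f\|_p\le N[f].
\end{equation}

\begin{proposition}\label{prop:contract}
If $N$ is large enough, then a.a.s.\ $[Tf]\le\frac12[f]$ for every $f\in D^p(G)$.
\end{proposition}

\begin{proof}
Assume the conclusions of Lemmas \ref{lem:equi} and \ref{lem:convex}, and fix a base word $w$. By \eqref{eq:top} we can choose vertices $v_0,\dots,v_J$ along $P_N$, from its left end to its right end, with gaps at most $l$ and with $J\le C_1H^N+1$. For a $\PP_w$-random realisation put
\[
x_j=\phi(v_j),\qquad g_j=x_j^{-1}x_{j+1}\in B(l).
\]
The element $x_0$ is the product of the labels of the leftmost rungs, and $w^{-1}x_J$ is the product of the labels of the rightmost rungs. By Lemma \ref{lem:equi}(2), each has law within $o(1)$ of $\nu$ in total variation. Therefore
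\[
\nabla_w(Tf)=\sum_g\nu(g)\big(\nabla_{wg}f-\nabla_gf\big)
\]
differs in $\ell^p$-norm by at most $o(1)[f]$ from
\[
\EE_w\big(\nabla_{x_J}f-\nabla_{x_0}f\big)=\sum_{j=0}^{J-1}\EE_w\big(\pi(x_j)\nabla_{g_j}f\big).
\]
By Lemma \ref{lem:convex}, the non-convex realisations contribute at most $o(1)[f]$ to the norm of this sum.

Fix $j$. For $g\in B(l)$ define
\[
\mu_g(x)=\PP_w(\text{convex},\ x_j=x,\ g_j=g).
\]
The convex realisations contribute $\sum_{g\in B(l)}\pi(\mu_g)\nabla_gf$ to the $j$th term. Each $\mu_g$ is supported in $B(r)$, where $r=E(A)\le Cl$. We have $\|\mu_g\|_\infty\le Cq^{-Nyl}$ by \eqref{eq:spread}. Also $\sum_g\|\mu_g\|_1\le1$, so H\"older's inequality gives $\sum_g\|\mu_g\|_1^{1-1/p}\le|B(l)|^{1/p}$. By Lemma \ref{lem:RD}, the contribution has norm at most
\[
\big(C\Lambda^2|B(l)|\,q^{-Nyl}\big)^{1/p}[f]\le\big(Cl^4q^{(3C_d+1-Ny)l}\big)^{1/p}[f].
\]
Since $p=c_0l\log q$, the factor $(Cl^4)^{1/p}$ tends to $1$. Summing over $j$ and using \eqref{eq:base}, we obtain
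\[
[Tf]\le\Big(C_0\,(C_1H^N+1)\,e^{(3C_d+1-Ny)/c_0}+o(1)\Big)[f].
\]
By \eqref{eq:params}, the first term in the parentheses tends to zero as $N\to\infty$. Fix $N$ so that it is less than $1/4$, and then let $l\to\infty$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Let $f\in D^p(G)$. By Proposition \ref{prop:contract} and \eqref{eq:step},
\[
\|T^{k+1}f-T^kf\|_p\le N2^{-k}[f].
\]
So $T^kf-f$ converges in $\ell^p(G)$ to some $f_1$. Since $[T^kf]\to0$, the function $f+f_1$ is constant. Thus $\ell^pH^1(G)=0$.

Now let $1\le p'\le p$ and $f\in D^{p'}(G)\subset D^p(G)$. After subtracting a constant, $f\in\ell^p(G)$. The group $G$ is non-amenable, so finitely supported functions $u$ satisfy $\|u\|_{p'}\le C_{G,p'}\|\mathrm du\|_{p'}$. Apply this to $u=\max(|f|-t,0)$ and let $t\downarrow0$. We get $f\in\ell^{p'}(G)$, so $\ell^{p'}H^1(G)=0$.

Hence a.a.s.\ $p(G)\ge c_0l\log q$. As $c_0<c(d)$ was arbitrary, the proof is complete.
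\end{proof}

\end{document}
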